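\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}

\title[Orbifold tangent flows of Ricci flow]{Obstructions to desingularization and orbifold tangent flows of $4$-dimensional Ricci flows}
\author{Claude}
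\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Bamler's theory, the tangent flows at a finite-time singularity of a closed $4$-dimensional Ricci flow are shrinking solitons which may have orbifold points. We show that such points do occur. We construct a smooth Ricci flow on a closed simply connected $4$-manifold whose only tangent flow at the singular time $T$ is a singular quotient of Page's Einstein metric. Its Ricci curvature is $O((T-t)^{-1})$, while its full curvature blows up like $(T-t)^{-1-\gamma}$ for an explicit $\gamma\approx0.373$, and Gibbons-Hawking ALE metrics bubble out. The construction is based on the preserved quantity which Ozuch associated with the dilations of a flat cone in order to obstruct Einstein desingularizations. Along the flow, this quantity is the rate of change of the size of the bubbles. It makes them grow on a spherical orbifold, and we show that the Weyl curvature of Page's metric reverses its sign.
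\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Ricci flow on a closed manifold $M$ is a family of metrics $\mathbf g(t)$ solving
\begin{equation}
\partial_t\mathbf g=-2\Ric(\mathbf g).\label{RF}
\end{equation}
If its maximal interval of existence $[0,T)$ is bounded, the curvature blows up at time $T$. The singularity is of \emph{Type I} if $(T-t)|\Rm|$ stays bounded, and of \emph{Type II} otherwise. In both cases, its first approximation is given by the \emph{tangent flows}, which are the limits of the parabolic rescalings at time $T$.

In this article, we turn an obstruction to the existence of Einstein metrics into a construction of Ricci flows whose tangent flows are singular.

\subsection*{Tangent flows in dimension $4$}

Type I singularities are modeled on smooth gradient shrinking solitons \cite{EMT}. Without this assumption, Bamler \cite{Bam1,Bam2,Bam3} proved that tangent flows in dimension $4$ are gradient shrinking solitons on \emph{orbifolds} with isolated singular points. It has remained open whether these points actually arise, see the introduction of \cite{DO}.

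The known results pointed towards smoothness. Finite-time singularities on compact K\"ahler surfaces are always of Type I \cite{CCHZ}, see also \cite{XZ}. A closed $4$-dimensional flow with bounded scalar curvature has no finite-time singularity \cite{OAI}. The Type II neckpinches of \cite{AIK} have cylindrical tangent flows. Appleton \cite{App} found the Eguchi-Hanson metric and its flat asymptotic cone among the blow-up limits of some noncompact flows, but the only nonflat shrinking soliton on his list is the smooth cylinder $\RR\times\mathbb{RP}^3$. Singular shrinking solitons had been reached by closed flows in higher dimensions \cite{LTZ,Sto}.

Our main result answers the question.

\begin{thm}\label{main}
There is a smooth Ricci flow $(\mathbf g(t))_{t\in[0,T)}$, $T<\infty$, on a closed simply connected $4$-manifold $M$ with the following behavior as $t\to T$.
\begin{enumerate}
\item The metrics $\mathbf g(t)/(T-t)$ converge in the Gromov-Hausdorff sense, and smoothly away from the singular points of the limit, to a quotient of Page's Einstein metric with four singularities $\CC^2/\mathbb Z_3$. The shrinking flow of this orbifold is the only tangent flow at time $T$.
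\item One has $|\Ric(\mathbf g(t))|\leqslant C/(T-t)$.
\item The quantity $(T-t)^{1+\gamma}\max_M|\Rm(\mathbf g(t))|$ has a positive finite limit, where
$$\gamma=\frac{1+6\nu^2+\nu^4}{4(1-\nu^4)}\approx0.373$$
and $\nu\approx0.2817$ is the root of $\nu^4+4\nu^3-6\nu^2+12\nu-3$ in $(0,1)$. At the scale of the maximal curvature, a Gibbons-Hawking ALE metric with three centers bubbles out at each singular point.
\end{enumerate}
\end{thm}

\begin{rem}
In particular, in dimension $4$, a Type I bound on the scalar curvature, or even on the Ricci curvature, does not force the singularity to be of Type I. The theorem of \cite{CCHZ} therefore does not extend to Riemannian flows under such a bound.
\end{rem}

\subsection*{The obstruction to the desingularization as a velocity}

Consider an orbifold $(M_o,g_o)$ with $\Ric(g_o)=\Lambda g_o$, and a Ricci-flat ALE metric $(N,g_b)$ to be glued at a singular point. Write $g_o=\e+H_2+\dots$ at this point and $g_b=\e+H^4+\dots$ at infinity, where $\e$ is the flat metric. Building on \cite{Biq,BH}, Ozuch \cite{Ozu} showed that the conformal Killing vector field $r\partial_r$ of the cone produces a preserved integral quantity $\cT$, bilinear in $H_2$ and $H^4$, which obstructs the perturbation of the gluing to an Einstein metric. It is the sum of a term in $\Lambda$, whose sign is the same for every $g_b$, and of an interaction between the two Weyl curvatures.

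We normalize $\cT$ into a number $\lambda$ in Definition \ref{def lambda}. Along the flow $\partial_\tau g=-2(\Ric-\Lambda g)$, the size $\epsilon$ of the bubble should satisfy $\dot\epsilon\approx\lambda\epsilon$. This dynamical reading of gluing obstructions is due to Brendle and Kapouleas \cite{BK}. Deruelle and Ozuch \cite{DO} developed it for hyperk\"ahler bubbles, whose parameters $\zeta$ follow $\dot\zeta=2\mathbf R^+\zeta$, where $\mathbf R^+$ is the selfdual curvature at the singular point. They obtained ancient flows coming out of spherical orbifolds, and immortal flows converging to orbifolds with $\Lambda<0$ and $\mathbf R^+<0$.

A finite-time singularity requires $\Lambda>0$. Then $\mathbf R^+$ is never negative definite, since its trace is $\Lambda$, and the orbifold has unstable directions of its own. We show that the sign of the single number $\lambda$ is nevertheless enough, once symmetries leave no other deformation of the bubble. This is the meaning of \emph{admissible} below, see Definition \ref{def admissible}.

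\begin{thm}\label{general}
Let $(M_o,g_o,G,N,g_b)$ be an admissible configuration with $\lambda<0$, and set $\gamma:=-\lambda/\Lambda$ and $T:=1/(2\Lambda)$. Let $M$ be obtained by gluing $N$ at every singular point of $M_o$. There is a smooth Ricci flow $(\mathbf g(t))_{t\in[0,T)}$ on $M$ such that, as $t\to T$:
\begin{enumerate}
\item $\mathbf g(t)/(2\Lambda(T-t))$ converges to $(M_o,g_o)$ in the Gromov-Hausdorff sense and smoothly away from the singular points, and the shrinking flow of $(M_o,g_o)$ is the only tangent flow at time $T$,
\item $|\Ric(\mathbf g(t))|\leqslant C/(T-t)$,
\item $(T-t)^{1+\gamma}\max_M|\Rm(\mathbf g(t))|$ has a positive finite limit, and at suitable base points $(T-t)^{-1-\gamma}\mathbf g(t)$ converges smoothly to a multiple of $g_b$.
\end{enumerate}
\end{thm}

The proof uses two classical tools from the construction of blow-up solutions: energy estimates with a modulated scale, as in \cite{RS}, and Wa\.zewski's retraction argument for finitely many unstable modes, as in \cite{AIK,Sto}. It requires no information on the stability or the rigidity of $g_o$, and the simplest gluing is a sufficient approximation.

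\subsection*{Reversing the sign of the obstruction}

On a spherical orbifold, $\lambda=\Lambda/3$ for every bubble, so that a large Weyl curvature is needed. Page's metric \cite{Pag} on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ contains a totally geodesic sphere of self-intersection $+1$ whose area $\mathcal A$ is less than $6\pi/\Lambda$. At the singular points of a $\mathbb Z_3$-quotient which lie on this sphere, we find a bubble with
$$\lambda=\frac12\Big(\Lambda-\frac{6\pi}{\mathcal A}\Big)<0.$$
An isometry reversing the orientation takes care of the other singular points.

Our flows become extinct at time $T$, and their initial metrics are selected in a finite-dimensional family. We make no claim of stability. The question of \cite{DO} about spherical and cylindrical orbifolds is not affected by our result.

\begin{quest}
Can a noncompact shrinking soliton with orbifold points be a tangent flow of a closed $4$-dimensional Ricci flow? Are all tangent flows smooth for generic initial metrics?
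\end{quest}

\section{Scaling of Ricci-flat ALE metrics and preserved quantities}

In this section, we describe the deformation of a Ricci-flat ALE metric by scaling, and we define $\lambda$. The deformation and the integral identities come from \cite{Biq,BH} and \cite[Section 4]{Ozu}. We include the short proofs, since the signs matter.

\begin{note}
We write $\Delta=-\nabla^*\nabla$ on functions, $\delta=-\operatorname{div}$, and $Bk=\delta k+\frac12d\tr k$ for the Bianchi operator. The Lichnerowicz Laplacian $\Delta_L$ has principal part $\nabla^*\nabla$, and the linearized Ricci curvature is $\Ric^{(1)}(k)=\frac12\Delta_Lk-\delta^*Bk$, see \cite[1.174]{Bes}. The curvature operator $\mathbf R$ of the unit sphere is the identity. Expansions in powers of $r$ are understood to hold with all derivatives.
\end{note}

\subsection{The exact volume gauge}

Let $(N,g_b)$ be a smooth complete nonflat Ricci-flat ALE $4$-manifold asymptotic to $\RR^4/\Gamma$. Let $u$ satisfy $\Delta u=8$ and $u\sim r^2$ at infinity. We set $X:=\frac12\nabla u$, denote by $\phi_s$ its flow, and define
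$$o:=2g_b-\mathcal L_Xg_b=2g_b-\Hess u.$$
Since $g_b$ is Ricci-flat and $\Delta u$ is constant,
\begin{equation}
\tr o=0,\qquad\delta o=0,\qquad\Delta_Lo=0.\label{TT}
\end{equation}
Moreover $o\neq0$. Otherwise the $\phi_s$ would be nontrivial homotheties, which is impossible because $0<\max|\Rm|<\infty$.

\begin{defn}
A chart at infinity is an \emph{exact volume gauge} if $X=r\partial_r$ and $g_b=\e+H^4+O(r^{-5})$ in this chart, where the components of $H^4$ are homogeneous of degree $-4$.
\end{defn}

\begin{lem}\label{straighten}
Assume that in some chart, $g_b=\e+H+O(r^{-5})$ and $X=r\partial_r+Z+O(r^{-4})$, where the components of $H$ and $Z$ are homogeneous of degrees $-4$ and $-3$. Then there is an exact volume gauge. It is equivariant under any group of isometries which preserves $X$ and acts linearly in the first chart.
\end{lem}
\begin{proof}
We work on the cover of the end. For $|y|$ large, set
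$$\Xi(y):=\lim_{s\to\infty}e^{-s}\phi_s(y)=y+\int_0^\infty e^{-s}(X-r\partial_r)(\phi_s(y))\,ds.$$
The integral converges with all derivatives, and $\Xi(y)=y+\frac14Z(y)+O(r^{-4})$. Thus $\Xi$ is an equivariant diffeomorphism near infinity, and $\Xi\circ\phi_s=e^s\,\Xi$. It is the required chart, with $H^4=H-\frac14\mathcal L_Z\e$.
\end{proof}

We fix such a gauge. Using $\phi_s$, we extend it to an embedding of $(\RR^4\setminus\{0\})/\Gamma$ in $N$, and we set $r=0$ outside the image. Then $r$ is continuous and proper, and $r\circ\phi_s=e^sr$. The metrics
$$g_\epsilon:=\epsilon^2\phi_{-\log\epsilon}^*\,g_b$$
all live on $N$. They satisfy $g_\epsilon=\e+\epsilon^4H^4+O(\epsilon^5r^{-5})$ for $r\geqslant\epsilon$, and
$$o_\epsilon:=\epsilon\partial_\epsilon g_\epsilon=\epsilon^2\phi_{-\log\epsilon}^*\,o.$$
So the derivative of this family satisfies \eqref{TT} with respect to $g_\epsilon$, which is the purpose of the gauge.

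\begin{lem}\label{pohozaev}
We have $o=4H^4+O(r^{-5})$ and
\begin{equation}
\|o\|^2_{L^2}=-8\int_{\Sp^3/\Gamma}H^4(\partial_r,\partial_r).\label{norm o}
\end{equation}
Moreover, compactly supported functions on $N$ satisfy the Hardy inequality $\|f/\max(r,1)\|_{L^2}\leqslant C\|\nabla f\|_{L^2}$.
\end{lem}
\begin{proof}
The expansion follows from $\mathcal L_{r\partial_r}H^4=-2H^4$. By \eqref{TT}, we have $|o|^2=-\langle o,\Hess u\rangle=-2\operatorname{div}(o(X,\cdot))$. Integrating over $\{r\leqslant R\}$ and letting $R\to\infty$ gives \eqref{norm o}.

For a large constant $C$, the function $v=u+C$ is comparable to $\max(r,1)^2$ and satisfies $|\nabla v|^2\leqslant6v$. Hence $\Delta\log v\geqslant2/v$. We multiply by $f^2$, integrate by parts and apply the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The preserved quantity}

For any symmetric $2$-tensor $k$ and any compact domain $\Omega\subset N$ with outward normal $n$, the properties \eqref{TT} and Green's formula give
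\begin{equation}
\int_\Omega\big\langle\Ric^{(1)}(k),o\big\rangle=\int_{\partial\Omega}\tfrac12\langle k,\nabla_no\rangle-\tfrac12\langle\nabla_nk,o\rangle-o(Bk,n).\label{flux}
\end{equation}
The left-hand side is therefore determined at the boundary, whatever the topology of $\Omega$ is.

Let now $(M_o,g_o)$ be an orbifold with $\Ric(g_o)=\Lambda g_o$ and a singular point $p$ modeled on $\RR^4/\Gamma$. In normal coordinates at $p$, we have $g_o=\e+H_2+O(r^3)$, where at the point $y$,
\begin{equation}
H_2(v,v)=-\tfrac13\langle\mathbf R_p(y\wedge v),y\wedge v\rangle.\label{H2}
\end{equation}
In particular $H_2(\partial_r,\cdot)=0$ and $\tr H_2=-\Lambda r^2/3$. The first identity gives $\delta_\e H_2(r\partial_r)=\tr H_2$, and so
\begin{equation}
B_\e H_2(\partial_r)=-\tfrac23\Lambda r.\label{BH2}
\end{equation}

\begin{defn}\label{def lambda}
We set
$$\cT:=\int_{\Sp^3/\Gamma}3\langle H_2,H^4\rangle+H^4(B_\e H_2,\partial_r)\qquad\text{and}\qquad\lambda:=\frac{8\,\cT}{\|o\|_{L^2}^2}.$$
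\end{defn}

By homogeneity, the right-hand side of \eqref{flux}, computed for the metric $\e$ with $H_2$ and $4H^4$ in place of $k$ and $o$, equals $-4\cT$ on every sphere $\{r=R\}$.

\begin{rem}
If $g_o$ has constant curvature, then $H_2=-\frac\Lambda9r^2(\e-dr^2)$. Since $H^4$ is traceless, \eqref{norm o} and \eqref{BH2} give $\lambda=\Lambda/3$. This is the obstruction of \cite{Ozu} to the desingularization of spherical and hyperbolic orbifolds.
\end{rem}

Let $\dot H^1(N)$ be the space of symmetric $2$-tensors $k$ with $\nabla k$ and $k/\max(r,1)$ in $L^2$. Compactly supported tensors are dense in it, and the quadratic form $Q_b(k)=\int_N\langle\Delta_Lk,k\rangle$ extends to it continuously.

\begin{defn}\label{def admissible}
A configuration $(M_o,g_o,G,N,g_b)$ is \emph{admissible} if:
\begin{enumerate}
\item $(M_o,g_o)$ is a closed connected Einstein $4$-orbifold with $\Lambda>0$ and with $m\geqslant1$ isolated singular points, on which a finite group of isometries $G$ acts transitively,
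\item $(N,g_b)$ is asymptotic to the tangent cone at a singular point $p$, and the stabilizer $G_p$ acts on it by isometries which preserve $X$ and coincide with the action on the cone in an exact volume gauge,
\item $Q_b(k)\geqslant0$ for every $G_p$-invariant $k\in\dot H^1(N)$, with equality only if $k\in\RR\,o$.
\end{enumerate}
\end{defn}

\section{The desingularized metrics}

We now fix an admissible configuration with $\lambda<0$. We glue the bubbles, compute the component of the error along the scaling deformation, and prove a coercivity estimate in the other directions.

\subsection{Gluing}\label{gluing}

Let $P_o:=\Delta_L-2\Lambda$ act on the $G$-invariant symmetric $2$-tensors of $(M_o,g_o)$. Let $(\psi_j)_j$ be an orthonormal basis of eigentensors, with eigenvalues $\mu_1\leqslant\mu_2\leqslant\dots$. We choose
\begin{equation}
a\in(3,\tfrac72)\quad\text{such that}\quad\sigma:=a|\lambda|\ \text{ is not an eigenvalue,}\label{choice a}
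\end{equation}
and we define $J$ by $\mu_J<\sigma<\mu_{J+1}$. Note that $\mu_1<0$, since $P_og_o=-2\Lambda g_o$.

We next fix a small radius $r_0$, and set $K:=g_o-\e$ on $\{r<3r_0\}$. For $r_0$ small enough, there are smooth $G$-invariant tensors $\psi_1^*,\dots,\psi_J^*$ vanishing on the balls of radius $2r_0$ around the singular points, with $\langle\psi_i^*,\psi_j\rangle_{L^2}=\delta_{ij}$ for $i,j\leqslant J$. Indeed, the matrix of the products of cut-offs of the $\psi_i$ with the $\psi_j$ is close to the identity.

The manifold $M$ is obtained by replacing the ball $\{r<3r_0\}$ at $p$ by $\{r<3r_0\}\subset N$, and by transporting this operation to the other singular points with $G$. The group $G$ acts on $M$. We describe all objects near $p$ only, and we extend $r$ by the constant $3r_0$ outside the glued regions.

Let $\eta$ be a smooth cut-off function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and let $\chi:=1-\eta(r/r_0)$. For small $\epsilon$, we define a $G$-invariant metric on $M$ by
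$$\bar g_\epsilon:=\begin{cases}g_\epsilon+\eta(r/\epsilon)K&\text{on }\{r\leqslant r_0\},\\ g_o+\chi\,(g_\epsilon-\e)&\text{on }\{r\geqslant2\epsilon\}.\end{cases}$$
The two formulas agree on the overlap. From now on, norms, integrals and covariant derivatives are those of $\bar g_\epsilon$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(M)$ unless they appear under an integral. We use the notations
\begin{gather*}
\rho:=\max(r,\epsilon),\qquad w:=\epsilon^4\rho^{-4},\qquad\cD:=\epsilon\partial_\epsilon,\qquad\bar o:=\cD\bar g_\epsilon,\\
E:=\Ric(\bar g_\epsilon)-\Lambda\bar g_\epsilon,\qquad P:=\Delta_L-2\Lambda,\qquad\psi_{j,\epsilon}:=\eta(r/\epsilon)\psi_j,\\
Q(h):=\langle Ph,h\rangle,\qquad\|h\|_1^2:=\|\nabla h\|^2+\|h/\rho\|^2,\qquad y(h):=\big(\langle h,\psi_{j,\epsilon}\rangle\big)_{j\leqslant J}\in\RR^J.
\end{gather*}
The derivative $\cD$ is taken at a fixed point of $M$. A tensor $S$ is $\cO(f)$ if $|\nabla^kS|\leqslant C_k\rho^{-k}f$ for all $k$, uniformly in $\epsilon$.

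The metrics $\bar g_\epsilon$ have uniformly bounded geometry at the scale $\rho$. We have $\int\rho^{-q}\leqslant C_q\epsilon^{4-q}$ for $q>4$, and therefore
\begin{equation}
\|w\|\leqslant C\epsilon^2,\qquad\int w|h|\leqslant C\epsilon^3\|h\|_1,\qquad\int w|h|^2\leqslant C\epsilon^2\|h\|_1^2.\label{integrals}
\end{equation}
We also have $\int w\leqslant C\epsilon^4|\log\epsilon|$. Finally, the Hardy inequality of Lemma \ref{pohozaev}, rescaled and applied to $\chi|h|$, gives
\begin{equation}
\|h\|_1^2\leqslant C\big(\|\nabla h\|^2+\|h\|^2\big).\label{hardy}
\end{equation}

\begin{lem}\label{pointwise}
The tensors $\bar o$, $\cD\bar o$, $P\bar o$, $E$, $\cD E$ and $\cD\psi_{j,\epsilon}$ are $\cO(w)$. Moreover, $P\psi_{j,\epsilon}-\mu_j\psi_{j,\epsilon}=\cO(\rho^{-2}w)$ and $\Rm(\bar g_\epsilon)=\cO(1+\rho^{-2}w)$.
\end{lem}
\begin{proof}
On $\{r\geqslant r_0\}$, the tensor $\bar g_\epsilon-g_o$ and its $\cD$-derivatives are $\cO(\epsilon^4)$, which gives all the estimates there. On $\{r\leqslant r_0\}$, we have $o_\epsilon=\cO(w)$, $\cD o_\epsilon=\cO(w)$ and
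\begin{equation}
\bar g_\epsilon-g_\epsilon=\cO(\rho^2),\qquad\bar o-o_\epsilon=-\tfrac r\epsilon\,\eta'(r/\epsilon)K=\cO(\rho^2w).\label{compare}
\end{equation}
This gives the bounds on $\bar o$, $\cD\bar o$ and $\Rm$. The operators $\Delta_L$ and $\Ric^{(1)}$ of $g_\epsilon$ annihilate $o_\epsilon$. By \eqref{compare}, both $P\bar o$ and $\cD E=\Ric^{(1)}_{\bar g_\epsilon}(\bar o)-\Lambda\bar o$ are then $\cO(w)$.

On $\{r\leqslant2\epsilon\}$, the weight $w$ is comparable to $1$, and $E=\cO(1)$ by \eqref{compare}. On $\{2\epsilon\leqslant r\leqslant r_0\}$, set $f(s,s'):=\Ric(\e+s(g_\epsilon-\e)+s'K)$. Then $\partial_s\partial_{s'}f=\cO(\rho^{-2}\cdot w\cdot\rho^2)$, while $f(0,0)=f(1,0)=0$ and $f(0,1)=\Lambda g_o$. Hence $f(1,1)=\Lambda g_o+\cO(w)$, that is $E=\cO(w)$.

The estimates on $\psi_{j,\epsilon}=\cO(1)$ are immediate on $\{r\leqslant2\epsilon\}$. Elsewhere, they follow from $\psi_{j,\epsilon}=\psi_j$ and $\bar g_\epsilon-g_o=\cO(w)$.
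\end{proof}

\subsection{The error in the direction of the scaling}

\begin{prop}\label{projection}
As $\epsilon\to0$,
$$\|\bar o\|^2=m\epsilon^4\|o\|_{L^2}^2+O(\epsilon^6)\qquad\text{and}\qquad-2\langle E,\bar o\rangle=\lambda\,m\epsilon^4\|o\|_{L^2}^2+O(\epsilon^{9/2}).$$
\end{prop}
\begin{proof}
Let $R:=\epsilon^{1/2}$. Both integrands are $O(w^2)$, so the region $\{r\geqslant R\}$ contributes $O(\epsilon^8R^{-4})=O(\epsilon^6)$. On $\{r\leqslant R\}$, we replace $\bar o$ by $o_\epsilon$, and the inner product and volume form by those of $g_\epsilon$. By \eqref{compare}, this costs $O(\int\rho^2w^2)=O(\epsilon^6)$. The first formula follows.

For the second one, set $k:=\eta(r/\epsilon)K$. On $\{r\leqslant R\}$,
$$E=\Ric^{(1)}_{g_\epsilon}(k)-\Lambda g_\epsilon+\cO(\rho^2).$$
The term $\Lambda g_\epsilon$ is pointwise orthogonal to $o_\epsilon$. The remainder contributes $O(\epsilon^4R^2)=O(\epsilon^5)$. To the first term, we apply \eqref{flux} for the metric $g_\epsilon$. On $\{r=R\}$, we have
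$$k=H_2+\cO(R^3),\qquad o_\epsilon=4\epsilon^4H^4+\cO(\epsilon^5R^{-5}),\qquad g_\epsilon=\e+\cO(\epsilon^4R^{-4}).$$
The boundary term is thus $-4\epsilon^4\cT+O\big(\epsilon^4(R+\epsilon/R)\big)$. We sum over the $m$ bubbles and use $8\cT=\lambda\|o\|^2_{L^2}$.
\end{proof}

\subsection{Coercivity}

\begin{prop}\label{coercive}
Let $C_0:=\sigma-\mu_1+1$. There is $c>0$ such that, for all small $\epsilon$ and all $G$-invariant $h$ with $\langle h,\bar o\rangle=0$,
$$Q(h)+C_0|y(h)|^2\geqslant\sigma\|h\|^2+c\|h\|_1^2.$$
\end{prop}
\begin{proof}
Otherwise, there are $\epsilon_i\to0$ and invariant tensors $h_i\perp\bar o$ with $\|h_i\|_1=1$ and
\begin{equation}
\limsup_i\big(Q(h_i)+C_0|y(h_i)|^2-\sigma\|h_i\|^2\big)\leqslant0.\label{contradiction}
\end{equation}
Up to a subsequence, $h_i$ converges weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$ on the regular part of $M_o$, to a $G$-invariant $h_\infty\in H^1(M_o)$. The rescaled tensors $\epsilon_i^{-1}\phi_{\log\epsilon_i}^*h_i$ converge in the same sense on $N$, to a $G_p$-invariant $k\in\dot H^1(N)$.

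For every $L>1$, the region $\{r\geqslant L\epsilon_i\}$ contributes at most $C/L$ to $\epsilon_i^{-3}\langle h_i,\bar o\rangle$, by the Cauchy-Schwarz inequality. The orthogonality therefore passes to the limit, and $\int_N\langle k,o\rangle=0$.

Apart from $\|\nabla h_i\|^2$, the terms of \eqref{contradiction} involve no derivative of $h_i$. The zeroth order part of $P$ is bounded by $C(1+\rho^{-2}w)$, so the neck $\{L\epsilon_i\leqslant r\leqslant1/L\}$ contributes $O(L^{-2})$ to these terms. They consequently converge to the sum of the corresponding terms for $h_\infty$ and for the $m$ copies of $k$. The gradient term is lower semicontinuous, so
$$\Big(\langle P_oh_\infty,h_\infty\rangle+C_0\sum_{j\leqslant J}\langle h_\infty,\psi_j\rangle^2-\sigma\|h_\infty\|^2\Big)+m\,Q_b(k)\leqslant0.$$
The expression in parentheses is positive unless $h_\infty=0$, by the choice of $J$ and $C_0$. By admissibility, $Q_b(k)$ is positive unless $k=0$. Hence both limits vanish.

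It follows that $\|h_i\|\to0$ and that all the terms without derivatives tend to $0$. Then $\|\nabla h_i\|\to0$ by \eqref{contradiction}. This contradicts \eqref{hardy} and $\|h_i\|_1=1$.
\end{proof}

\section{Construction of the flow}

In this section, we prove Theorem \ref{general}. We look for a solution of the normalized flow of the form $g=\bar g_{\epsilon(\tau)}+h(\tau)$, with $h\perp\bar o$ and $|h|\leqslant C\epsilon^3/\rho$.

\subsection{The modulated Ricci-DeTurck flow}

Let $Y^k:=g^{ij}\big(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(\bar g_\epsilon)\big)$ be the DeTurck vector field of $g=\bar g_\epsilon+h$. One has the classical expansion
$$-2(\Ric(g)-\Lambda g)+\mathcal L_Yg=-2E-Ph+\cN(h),$$
where $\cN(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm(\bar g_\epsilon)*h*h$, with coefficients depending smoothly on $h$. We consider the system
\begin{equation}
\dot\epsilon=\beta\epsilon,\qquad\partial_\tau h=-2E-Ph+\cN(h)-\beta\bar o,\label{system}
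\end{equation}
where
\begin{equation}
\beta:=\frac{\langle-2E-Ph+\cN(h),\bar o\rangle}{\|\bar o\|^2-\cD\langle h,\bar o\rangle}.\label{beta}
\end{equation}
Here $\cD\langle h,\bar o\rangle$ is computed with $h$ fixed. It includes the variation of the inner product and of the volume form, and it is $O(\int w|h|)$ by Lemma \ref{pointwise}.

For a solution of \eqref{system}, the metric $g$ satisfies $\partial_\tau g=-2(\Ric(g)-\Lambda g)+\mathcal L_Yg$. The choice of $\beta$ makes $\langle h,\bar o\rangle$ constant in time. For $\epsilon_0$ small and $z\in\RR^J$ with $|z|\leqslant\epsilon_0^a$, we take the initial data
\begin{equation}
\epsilon(0)=\epsilon_0,\qquad h(0)=\sum_{j\leqslant J}z_j\psi_j^*.\label{initial}
\end{equation}
On the support of $h(0)$, we have $\bar o=0$ and $\bar g_\epsilon=g_o$. Hence $\langle h(0),\bar o\rangle=0$ and $y(h(0))=z$. By Lemma \ref{wellposed}, there is a unique maximal solution. It is smooth and $G$-invariant, and it satisfies $\langle h,\bar o\rangle=0$ at all times. We write $y=y(h(\tau))$.

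\subsection{A priori estimates}

We measure $h$ with the norm $[h]$ of Appendix \ref{appendix}, which controls $\rho|h|$, $\rho^2|\nabla h|$, $\rho^3|\nabla^2h|$ and the corresponding H\"older seminorm of $\nabla^2h$.

\begin{prop}\label{apriori}
There are constants $A$ and $C$ with the following property for all small $\epsilon_0$. If the solution exists and satisfies $|y|\leqslant2\epsilon^a$ on $[0,\tau_1]$, then on this interval
\begin{equation}
[h]\leqslant A\epsilon^3,\qquad|\beta-\lambda|\leqslant C\epsilon^{1/2},\qquad|\dot y_j+\mu_jy_j|\leqslant C\epsilon^{7/2}.\label{estimates}
\end{equation}
\end{prop}
\begin{proof}
Let $A\geqslant1$ be a constant to be chosen, and assume that $2A^2\epsilon_0\leqslant1$. We work on an interval $[0,\tau_2]\subset[0,\tau_1]$ on which $[h]\leqslant A\epsilon^3$ and $\epsilon\leqslant2\epsilon_0$. Both inequalities are strict at $\tau=0$, because $a>3$. \emph{The constants $C$ below do not depend on $A$.} Since $A^2\epsilon\leqslant1$, we have
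\begin{equation}
|h|\leqslant\epsilon^{5/2}\rho^{-1},\qquad\|\cN(h)\|_{C^{0,1/2}_\rho(x)}\leqslant CA^2\epsilon^6\rho^{-4}\leqslant C\epsilon w,\qquad\|\cN(h)\|\leqslant C\epsilon^3.\label{nonlinear}
\end{equation}

\emph{Step 1: the scale.} By \eqref{nonlinear}, $\int w|h|\leqslant C\epsilon^{11/2}$. This bounds both $\cD\langle h,\bar o\rangle$ and $\langle Ph,\bar o\rangle=\langle h,P\bar o\rangle$. Moreover $|\langle\cN(h),\bar o\rangle|\leqslant C\epsilon^5$. With Proposition \ref{projection}, the formula \eqref{beta} gives $|\beta-\lambda|\leqslant C\epsilon^{1/2}$. In particular, $\beta$ is bounded and negative, and $\epsilon\leqslant\epsilon_0$.

\emph{Step 2: the low modes.} We differentiate $y_j=\langle h,\psi_{j,\epsilon}\rangle$, move $P$ to $\psi_{j,\epsilon}$, and use Lemma \ref{pointwise}:
$$|\dot y_j+\mu_jy_j|\leqslant C\int\big(w+\rho^{-2}w|h|\big)\leqslant C\big(\epsilon^4|\log\epsilon|+\epsilon^{7/2}\big)\leqslant C\epsilon^{7/2}.$$

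\emph{Step 3: the energy.} We first pair \eqref{system} with $h$. The term $\beta\bar o$ disappears, and the variation of the inner product contributes $O(\int w|h|^2)$. By \eqref{integrals},
$$\frac12\frac d{d\tau}\|h\|^2\leqslant-Q(h)+C\epsilon^3\|h\|_1+C\epsilon^2\|h\|_1^2.$$
Since $|y|\leqslant\epsilon^3$, Proposition \ref{coercive} yields
\begin{equation}
\frac12\frac d{d\tau}\|h\|^2\leqslant-\sigma\|h\|^2-\frac c2\|h\|_1^2+C\epsilon^6.\label{L2}
\end{equation}

In order to control $\|h\|_1$ at each time, we also consider
$$\mathcal I:=\tfrac12Q(h)+2\langle E,h\rangle.$$
By \eqref{integrals} and Proposition \ref{coercive},
\begin{equation}
\tfrac c4\|h\|_1^2-C\epsilon^6\leqslant\mathcal I\leqslant C\big(\|h\|_1^2+\epsilon^6\big).\label{I bounds}
\end{equation}
Since $\bar o=\cO(1)$, the $\cD$-derivatives of the connection and of the curvature are $O(\rho^{-1})$ and $O(\rho^{-2})$. Hence, for fixed $h$, we have $|\cD Q(h)|\leqslant C\|h\|_1^2$. We also have $|\cD\langle E,h\rangle|\leqslant C\epsilon^3\|h\|_1$ by Lemma \ref{pointwise}. Therefore
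$$\dot{\mathcal I}\leqslant\langle Ph+2E,\partial_\tau h\rangle+C\big(\|h\|_1^2+\epsilon^6\big).$$
By \eqref{system}, the first term on the right equals
$$-\|\partial_\tau h\|^2+\langle\cN(h),\partial_\tau h\rangle-\beta\langle\bar o,\partial_\tau h\rangle\leqslant\tfrac14\|\cN(h)\|^2+\beta^2\,\cD\langle h,\bar o\rangle,$$
where we differentiated the relation $\langle h,\bar o\rangle=0$ in time. With \eqref{integrals} and \eqref{nonlinear}, we obtain
\begin{equation}
\dot{\mathcal I}\leqslant C\big(\|h\|_1^2+\epsilon^6\big).\label{H1}
\end{equation}

Let $\mathcal E:=\frac12\|h\|^2+\kappa\mathcal I$. For a small fixed $\kappa>0$, the inequalities \eqref{L2}, \eqref{I bounds} and \eqref{H1} give $\dot{\mathcal E}+2\sigma\mathcal E\leqslant C\epsilon^6$, that is
$$\frac d{d\tau}\big(\epsilon^{-6}\mathcal E\big)\leqslant-(2\sigma+6\beta)\,\epsilon^{-6}\mathcal E+C.$$
By \eqref{choice a} and Step 1, $2\sigma+6\beta\geqslant(a-3)|\lambda|>0$. Since $\mathcal E(0)\leqslant C\epsilon_0^6$, we conclude that $\mathcal E\leqslant C\epsilon^6$. By \eqref{I bounds},
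\begin{equation}
\|h\|_1\leqslant C\epsilon^3.\label{energy bound}
\end{equation}

\emph{Step 4: pointwise estimates.} Fix $x\in M$ and $\tau\leqslant\tau_2$, and let $s:=\rho(x)$ at time $\tau$. We consider a ball of radius comparable to $s$ around $x$, and the nonnegative times in $[\tau-s^2,\tau]$. As $\beta$ and $s$ are bounded, $\epsilon$ and $\rho$ vary by a bounded factor on this cylinder. As $\partial_\tau\bar g_\epsilon=\cO(1)$, the metrics $s^{-2}\bar g_\epsilon$ are uniformly controlled there in one chart.

We have $\partial_\tau h+Ph=-2E+\cN(h)-\beta\bar o$, and the $C^{0,1/2}_\rho$ norm of the right-hand side is at most $Cw$ at each time. By \eqref{energy bound}, the $L^2$ norm of $h$ on the ball is at most $Cs\epsilon^3$. Lemma \ref{schauder}, rescaled, gives
$$\|h(\tau)\|_{C^{2,1/2}_\rho(x)}\leqslant C\big(s^2\cdot\epsilon^4s^{-4}+s^{-2}\cdot s\epsilon^3+\epsilon^a\big)\leqslant C\epsilon^3s^{-1}.$$
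The term $\epsilon^a$ comes from the initial data. It is only present if $\tau\leqslant s^2$, and then $\epsilon_0\leqslant C\epsilon(\tau)$.

Thus $[h]\leqslant C_*\epsilon^3$ on $[0,\tau_2]$, for a constant $C_*\geqslant1$ independent of $A$. We choose $A:=2C_*$ and then $\epsilon_0$ small. Both assumptions made on $[0,\tau_2]$ have been strictly improved, so they hold on $[0,\tau_1]$ by continuity.
\end{proof}

\subsection{Choice of the initial metric}

\begin{prop}\label{existence}
For every small $\epsilon_0$, there is $z$ such that the solution of \eqref{system} and \eqref{initial} exists for all $\tau\geqslant0$ and satisfies \eqref{estimates}.
\end{prop}
\begin{proof}
While $|y|\leqslant2\epsilon^a$, the estimates \eqref{estimates} hold. On bounded time intervals, $\epsilon$ and the denominator of \eqref{beta} are then bounded below, and $h$ is small in $C^0$ and bounded in $C^{2,1/2}$. By Lemma~\ref{wellposed}, the solution can be continued as long as $|y|\leqslant2\epsilon^a$.

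At a time when $|y|=\epsilon^a$, the estimates \eqref{estimates} give, for $\epsilon_0$ small,
\begin{equation}
\frac d{d\tau}\log\frac{|y|}{\epsilon^a}\geqslant-\mu_J-a\beta-C\epsilon^{7/2-a}\geqslant\frac{\sigma-\mu_J}2>0.\label{exit}
\end{equation}
Assume that for every $z$ in the closed ball $\mathcal B\subset\RR^J$ of radius $\epsilon_0^a$, there is a first time $\tau(z)<\infty$ at which $|y|=\epsilon^a$. By \eqref{exit} and continuous dependence on the initial data, $\tau(z)$ is continuous in $z$. It vanishes on $\partial\mathcal B$. The map sending $z$ to the value of $\epsilon_0^a\epsilon^{-a}y$ at time $\tau(z)$ is then a retraction of $\mathcal B$ onto $\partial\mathcal B$, which is impossible. Hence $|y|<\epsilon^a$ at all times for some $z$.
\end{proof}

\subsection{The singularity}

\begin{proof}[Proof of Theorem \ref{general}]
Let $g(\tau)=\bar g_\epsilon+h$ be given by Proposition \ref{existence}, and let $\Phi_\tau$ be the diffeomorphisms of $M$ generated by $-Y$. Then
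$$\mathbf g(t):=e^{-2\Lambda\tau}\,\Phi_\tau^*g(\tau),\qquad\text{where}\quad e^{-2\Lambda\tau}=2\Lambda(T-t),$$
is a smooth solution of \eqref{RF} on $[0,T)$. By \eqref{estimates}, $\epsilon$ decays exponentially, so $\beta-\lambda$ is integrable and $\epsilon e^{-\lambda\tau}$ has a positive limit. Equivalently, $\epsilon^2(T-t)^{-\gamma}$ has a positive limit.

Differentiating the quasilinear equation \eqref{system} in space and repeating the estimate of Step 4 improves $[h]\leqslant A\epsilon^3$ to $h=\cO(\epsilon^3\rho^{-1})$. Consequently,
$$\Ric(g)-\Lambda g=\cO(w+\epsilon^3\rho^{-3})=\cO(1),\qquad\max_M|\Rm(g)|=\epsilon^{-2}\max_N|\Rm(g_b)|+O(1),$$
and $\epsilon^{-2}\phi^*_{\log\epsilon}\,g$ converges to $g_b$ smoothly on compact subsets of $N$. This proves (2) and (3).

The metrics $g(\tau)$ converge smoothly to $g_o$ on compact subsets of $\{r>0\}$. For $\delta\geqslant\epsilon$, each of the $m$ regions $\{r\leqslant\delta\}$ has diameter at most $C\delta$ and volume at most $C\delta^4$. This gives the Gromov-Hausdorff convergence.

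It remains to identify the tangent flows. They are the $\mathbb F$-limits \cite{Bam2,Bam3} of parabolic rescalings of $\mathbf g(t)$, endowed with probability measures which solve the conjugate heat equation on $[0,T)$. By Perelman's entropy bound and the heat kernel estimate of \cite[Theorem 7.1]{Bam1}, such measures have densities at most $C(T-t)^{-2}$. Their densities $v(\tau)$ with respect to the volume of $g(\tau)$ are therefore uniformly bounded, and $\{r\leqslant\delta\}$ has mass $O(\delta^4)$.

The function $v$ solves $\partial_\tau v=-\Delta v$ up to terms involving $Y$ and $\tr_g\Ric(g)-4\Lambda$, which tend to $0$ on compact subsets of $\{r>0\}$. For any $\tau_i\to\infty$, a subsequence of $v(\tau_i+\cdot)$ thus converges to a bounded solution of the backward heat equation on the regular part of $M_o$, defined for all real times. Being bounded, it extends across the singular points. By expansion in eigenfunctions, it is constant.

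The rescaled time slices hence converge, as metric measure spaces, to $(M_o,g_o)$ with its normalized volume. Along a subsequence, $\mathbb F$-convergence implies the Gromov-Wasserstein convergence of almost every time slice \cite{Bam2}. Every tangent flow is a shrinking soliton \cite{Bam3}, and it is therefore that of $(M_o,g_o)$, with constant potential.
\end{proof}

\section{A quotient of Page's metric}

We finally exhibit an admissible configuration with $\lambda<0$. We set $\mathsf j:=e^{2\pi i/3}$.

\subsection{The orbifold}

Let $\Sp^3\subset\CC^2$ fiber over the unit sphere $(\Sp^2,g_{\Sp^2})$, and let $\alpha$ be the $U(2)$-invariant connection form with period $4\pi$ along the Hopf fibers. With $\nu$ as in Theorem \ref{main}, set
$$\Lambda:=\frac{3(1+\nu^2)}{3+6\nu^2-\nu^4},\qquad F(x):=\frac{1+x^2+\frac\Lambda3(x^4-6x^2-3)}{1-x^2}.$$
Page's metric \cite{Pag} is
$$g_P=\frac{dx^2}F+4F\alpha^2+(1-x^2)g_{\Sp^2}\qquad\text{on }(-\nu,\nu)\times\Sp^3,$$
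and it satisfies $\Ric(g_P)=\Lambda g_P$. We have $F(\pm\nu)=0$, and the equation of $\nu$ means that $|F'(\pm\nu)|=\frac12$. The metric thus extends smoothly to the manifold $\mathcal P=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ obtained by collapsing the Hopf fibers at $x=\pm\nu$.

The group $U(2)$, the complex conjugation of $\CC^2$ and the reflection $x\mapsto-x$ act by isometries. Let $\Gamma$ be generated by $\operatorname{diag}(\mathsf j,\mathsf j^2)$. It acts freely on $\Sp^3$ and has two fixed points on each of the spheres $\{x=\pm\nu\}$. We set $(M_o,g_o):=(\mathcal P,g_P)/\Gamma$.

Let $\tilde G$ be generated by the matrices $\operatorname{diag}(\mathsf j^k,\mathsf j^l)$, the exchange of the two coordinates of $\CC^2$, the conjugation and the reflection. It has order $72$ and normalizes $\Gamma$. The group $G:=\tilde G/\Gamma$ acts transitively on the four singular points of $M_o$.

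The region $\{x>-\nu\}$ is equivariantly diffeomorphic to $\mathbb{CP}^2\setminus\{[1:0:0]\}$, and $S:=\{x=\nu\}$ corresponds to the line $\{z_0=0\}$. We use this orientation, so that $S\cdot S=1$. Let $p:=[0:1:0]$. Suitable multiples $(\xi_1,\xi_2)$ of $(z_0/z_1,z_2/z_1)$ identify the tangent space at $p$ isometrically with $\CC^2$. In these coordinates:
\begin{itemize}
\item $\operatorname{diag}(t_1,t_2)$ acts by $(t_1^{-1},t_2t_1^{-1})$, so $\Gamma$ is generated by $\operatorname{diag}(\mathsf j^{-1},\mathsf j)\in SU(2)$,
\item $G_p$ is the symmetric group on three letters, generated by $(\xi_1,\xi_2)\mapsto(\mathsf j\xi_1,\xi_2)$ and by the conjugation.
\end{itemize}
Let $I$ be the complex structure of this $\CC^2$, let $\omega_1$ be its K\"ahler form, and let $\omega_2+i\omega_3:=d\xi_1\wedge d\xi_2$. The group $G_p$ preserves the orientation. It acts on $\omega_1$ by the sign character, and on the span of $\omega_2,\omega_3$ by its irreducible $2$-dimensional representation $\mathsf V$.

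\begin{lem}\label{curvature}
The number $\lambda_1:=\langle\mathbf R_p\omega_1,\omega_1\rangle/|\omega_1|^2$ equals $\frac3{2(1-\nu^2)}$.
\end{lem}
\begin{proof}
Let $(e_1,\dots,e_4)$ be an oriented orthonormal frame at $p$, with $e_2=Ie_1$ tangent to $S$. Since $g_P$ is Einstein, the planes $e_1\wedge e_2$ and $e_3\wedge e_4$ have the same sectional curvature, and
$$\lambda_1=\langle\mathbf R(e_1\wedge e_2),e_1\wedge e_2\rangle+\langle\mathbf R(e_1\wedge e_2),e_3\wedge e_4\rangle.$$
The sphere $S$ is a component of the fixed set of a circle of isometries, so it is totally geodesic. The two terms are thus the curvatures of its tangent and normal bundles. They are constant along $S$ by $U(2)$-invariance, and their integrals are $2\pi\chi(S)=4\pi$ and $2\pi\,S\cdot S=2\pi$. The area of $S$ is $\mathcal A=4\pi(1-\nu^2)$, and $\lambda_1=6\pi/\mathcal A$.
\end{proof}

\subsection{The bubble}

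The map $\mathbf x=\frac16(|\xi_1|^2-|\xi_2|^2,2\xi_1\xi_2)$ from $\CC^2/\Gamma$ to $\RR\times\CC$ satisfies $|\mathbf x|=r^2/6$. It presents the flat metric in the Gibbons-Hawking form $V_0|d\mathbf x|^2+V_0^{-1}\vartheta_0^2$, with $V_0=\frac3{2|\mathbf x|}$ and $d\vartheta_0=*dV_0$. We split its center into an equilateral triangle:
$$\mathbf x_k:=(0,\mathsf j^k),\qquad V:=\frac12\sum_{k=0}^2\frac1{|\mathbf x-\mathbf x_k|},\qquad g_b:=V|d\mathbf x|^2+V^{-1}\vartheta^2,\qquad d\vartheta=*dV.$$
This defines a simply connected nonflat hyperk\"ahler ALE manifold $(N,g_b)$, see \cite{GH}.

\begin{prop}\label{bubble}
The configuration $(M_o,g_o,G,N,g_b)$ is admissible, and there is $b>0$ such that
\begin{equation}
H^4=-b\,r^{-4}\big(dr^2-(Idr)^2\big).\label{H4}
\end{equation}
\end{prop}
\begin{proof}
\emph{The chart and the action.} The triangle is centered at $0$, so $V-V_0$ has an expansion in homogeneous terms starting at degree $-3$ in $\mathbf x$. On $\{|\mathbf x|>2\}$, let $\varpi$ be the primitive of $*d(V-V_0)$ obtained by radial integration from infinity. This region is simply connected, so we can identify the ends of $N$ and of $\CC^2/\Gamma$ in such a way that $\vartheta=\vartheta_0+\varpi$. In this chart, $g_b=\e+H+O(r^{-6})$ with $H$ homogeneous of degree $-4$.

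Each element of $G_p$ covers an orthogonal map of $\RR\times\CC$ which preserves the triangle. It multiplies both $\vartheta_0$ and $\varpi$ by the determinant of this map, so it is an isometry of $g_b$ on the end. As $N$ is complete, simply connected and real-analytic, these isometries extend uniquely to $N$.

The function $u:=2\sum_k|\mathbf x-\mathbf x_k|$ is smooth and invariant on $N$, and $\Delta u=V^{-1}\Delta_{\RR^3}u=8$. It is the sum of $r^2$, of a term homogeneous of degree $-2$ in $r$, and of a remainder $O(r^{-4})$. Lemma \ref{straighten} provides an equivariant exact volume gauge.

\emph{The kernel.} We still denote by $\omega_j$ the parallel selfdual forms of $N$ asymptotic to the constant forms $\omega_j$. Every symmetric $2$-tensor is written uniquely as $k=fg_b+\sum_j\Omega_j\circ\omega_j$, where the $\Omega_j$ are anti-selfdual $2$-forms and $\circ$ is the composition of endomorphisms. In this decomposition, $\Delta_L$ acts as the Hodge Laplacian on $f$ and on each $\Omega_j$. Hence $Q_b(k)$ is a combination with positive coefficients of $\|df\|^2$ and the $\|d\Omega_j\|^2$, and $Q_b\geqslant0$.

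If $k\in\dot H^1(N)$ and $Q_b(k)=0$, then $f=0$ and the $\Omega_j$ are closed, hence harmonic. They are $O(r^{-1})$ by elliptic estimates, so their components are harmonic for $\e$ up to an error $O(r^{-7})$. Thus $\Omega_j=r^{-2}\Omega_j^0+O(r^{-3})$ with $\Omega_j^0$ constant. Closedness forces $\Omega_j^0=0$, so that $\Omega_j\in L^2$.

The space $\mathcal H$ of closed anti-selfdual $L^2$ forms injects into $H^2(N;\RR)$, see \cite{HHM}. The homology $H_2(N;\RR)$ has dimension $2$, and is generated by the spheres lying over the sides of the triangle. The periods of $(\omega_1,\omega_2,\omega_3)$ on these spheres are proportional to the components of the sides, the first one being the component along $\RR\times\{0\}$. Hence $[\omega_2],[\omega_3]$ is a basis of $H^2(N;\RR)$, which is therefore isomorphic to $\mathsf V$ as a representation of $G_p$.

The null space of $Q_b$ thus embeds equivariantly in $\mathsf V\otimes(\mathrm{sign}\oplus\mathsf V)$. The invariant elements of this representation form one line, contained in $\mathsf V\otimes\mathsf V$. This line contains $o\neq0$. The configuration is therefore admissible, and $o=\Omega_2\circ\omega_2+\Omega_3\circ\omega_3$ with $\Omega_2,\Omega_3\in\mathcal H$.

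\emph{The asymptotic term.} The leading terms of $\Omega_2$ and $\Omega_3$ are closed anti-selfdual forms on $\RR^4\setminus\{0\}$, with components homogeneous of degree $-4$. The inversion turns such a form into a closed selfdual form with components of degree $0$. These components are harmonic, hence constant.

Choose an orthonormal coframe $e^0=dr$, $e^1=\pm Idr$, $e^2$, $e^3$ in which $\omega_j=e^0\wedge e^j+e^k\wedge e^l$ for cyclic $(j,k,l)$. The pull-back of $\omega_j$ by the inversion is $r^{-4}\theta_j$, where $\theta_j=-e^0\wedge e^j+e^k\wedge e^l$, and $G_p$ acts on the $\theta_j$ as it does on the $\omega_j$. So $r^4H^4$ is an invariant combination with constant coefficients of the $\theta_i\circ\omega_j$ with $j\in\{2,3\}$. By Schur's lemma, it is a multiple of $\theta_2\circ\omega_2+\theta_3\circ\omega_3$. Since
$$\theta_j\circ\omega_j=(e^0)^2+(e^j)^2-(e^k)^2-(e^l)^2,$$
we obtain \eqref{H4} for some real number $b$. It is positive by \eqref{norm o}.
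\end{proof}

\subsection{The sign of the obstruction}

\begin{proof}[Proof of Theorem \ref{main}]
We compute $\lambda$. At a point $y\in\Sp^3$, the formulas \eqref{H2}, \eqref{BH2} and \eqref{H4} give
$$3\langle H_2,H^4\rangle+H^4(B_\e H_2,\partial_r)=b\Big(\frac23\Lambda-\langle\mathbf R_p(y\wedge Iy),y\wedge Iy\rangle\Big).$$
We have $y\wedge Iy=\frac12(\omega_1-\theta_1)$, and $\theta_1(y)$ is uniformly distributed on a sphere in the space of anti-selfdual forms. For an Einstein metric, $\mathbf R_p$ preserves this space and has trace $\Lambda$ on it. The mean of the sectional curvature above is therefore $\frac12(\lambda_1+\Lambda/3)$. Hence
$$\cT=\frac b2\,|\Sp^3/\Gamma|\,(\Lambda-\lambda_1),\qquad\text{while}\qquad\|o\|_{L^2}^2=8b\,|\Sp^3/\Gamma|$$
by \eqref{norm o}. We find $\lambda=\frac12(\Lambda-\lambda_1)$. By Lemma \ref{curvature},
$$-\frac\lambda\Lambda=\frac{3+6\nu^2-\nu^4}{4(1-\nu^4)}-\frac12=\frac{1+6\nu^2+\nu^4}{4(1-\nu^4)}>0.$$
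Theorem \ref{general} thus applies, with the announced value of $\gamma$.

Finally, the regular part of $M_o$ has fundamental group $\Gamma$, which is generated by a loop in the link of any singular point. Since $N$ is simply connected, so is $M$, by van Kampen's theorem.
\end{proof}

\appendix

\section{Function spaces and parabolic estimates}\label{appendix}

In this appendix, we define the weighted norms and state the two standard facts about parabolic equations that we used.

\subsection{Function spaces}

Fix $c_0>0$ so small that the balls $B(x,4c_0\rho(x))$ of $\bar g_\epsilon$ carry charts in which $\rho(x)^{-2}\bar g_\epsilon$ is uniformly controlled with all derivatives, and on which $\rho$ varies by a bounded factor. For a tensor $S$, we set
$$\|S\|_{C^{k,1/2}_\rho(x)}:=\sum_{l\leqslant k}\rho(x)^l\sup|\nabla^lS|+\rho(x)^{k+1/2}\,|\nabla^kS|_{1/2}.$$
The suprema and the H\"older seminorm $|\cdot|_{1/2}$, defined by parallel transport, are taken on $B(x,c_0\rho(x))$. We then define
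$$[h]:=\sup_{x\in M}\rho(x)\,\|h\|_{C^{2,1/2}_\rho(x)}.$$

\subsection{Parabolic estimates}

We need the Schauder estimate in the form which requires no H\"older regularity in time, since we only have a bound on $\beta$.

\begin{lem}[\cite{Bra,Lor}]\label{schauder}
Let $L(t)$ be second order operators acting on vector-valued functions on the ball $B_2\subset\RR^4$, with scalar and uniformly elliptic principal part. Assume that their coefficients are continuous in $t$ and uniformly bounded in $C^{0,1/2}(B_2)$. If $h$ is a smooth solution of $\partial_th+Lh=f$ on $B_2\times[t_0,t_1]$, with $t_1-t_0\leqslant1$, then
$$\|h(t_1)\|_{C^{2,1/2}(B_1)}\leqslant C\Big(\sup_t\|f\|_{C^{0,1/2}(B_2)}+\sup_t\|h\|_{L^2(B_2)}+\|h(t_0)\|_{C^{2,1/2}(B_2)}\Big).$$
The last term can be omitted if $t_1-t_0=1$.
\end{lem}

The references treat scalar equations, with the $C^0$ norm of $h$ on the right. The usual interpolation on nested cylinders absorbs the lower order coupling and replaces this norm by the $L^2$ norm.

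\begin{lem}\label{wellposed}
Consider smooth initial data $(\epsilon,h)$ such that $\epsilon$ is small, $|h|<\frac12$, and the denominator of \eqref{beta} is positive. Then \eqref{system} has a unique smooth solution for a short time, which depends continuously on the data. The time of existence is bounded below in terms of an upper bound on $\|h\|_{C^{2,1/2}}$ and of lower bounds on $\epsilon$ and on the denominator.
\end{lem}
\begin{proof}
The equation for $h$ is quasilinear, with principal part $g^{kl}\nabla_k\nabla_lh$. After one integration by parts in \eqref{beta}, $\beta$ is a smooth function of $(\epsilon,h)\in\RR_+\times C^1(M)$, so the nonlocal terms are of lower order. We freeze the principal part at the initial time. On a short interval $[0,\delta]$, consider pairs $(\epsilon,h)$ with the given initial values, in a bounded subset of $C^1\times C^{5/2,5/4}$. The remaining terms define a map of these pairs into $C^0\times C^{1/2,1/4}$, whose Lipschitz constant tends to $0$ with $\delta$. The contraction argument of \cite[Chapter 8]{Lun} gives existence, uniqueness and continuous dependence. Smoothness follows by differentiating the equations.
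\end{proof}

\end{document}
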